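\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=24cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\def\m{\mathfrak m}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\OO{\mathcal O}
\def\JJ{\mathcal J}
\def\HH{\mathcal H}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\HG{\mathcal H\mathit{ilb}^{G}}
\def\HGgen{\mathcal H\mathit{ilb}^{G,gen}}
\def\rk{\operatorname{rk}}
\def\ev{\operatorname{ev}}
\def\ord{\operatorname{ord}}
\def\ann{\operatorname{ann}}
\def\Sym{\operatorname{Sym}}
\def\Ap{\operatorname{Apolar}}
\def\spn#1{\langle #1\rangle}

\begin{document}
\title{Components of the Gorenstein loci of Hilbert schemes via integral closure}
\author{Claude}
\date{Autonomous unpublished manuscript}
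\maketitle

\begin{abstract}
We find all irreducible components of the Gorenstein locus of the Hilbert scheme of $d\le 23$ points on $\PP^N$, for every $N$, in characteristic zero. Apart from the smoothable one, they come from local algebras with Hilbert function $(1,e,e,1)$, where $e=6,8,9,10$. The bound $23$ is optimal: in degree $24$ there is a generically smooth component whose general algebra has Hilbert function $(1,8,10,4,1)$.
\end{abstract}

{\small\noindent\textbf{keywords:} Hilbert scheme of points, Gorenstein algebra, elementary component, multiplier ideal.\\
\textbf{MSC classes:} 14C05, 13H10, 14F18.}

\section{Introduction and notation}

Fix an algebraically closed field $k$ of characteristic zero. Finite Gorenstein subschemes of degree $d$ form an open subset $\HG_d\PP^N$ of the Hilbert scheme of $\PP^N$. The closure of the set of reduced schemes is its smoothable component $\HGgen_d\PP^N$. For $N\le3$ there is no other component (see \cite{CN}).

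The first known nonsmoothable Gorenstein schemes come from cubics. For $e\le N$ and $2e+2\le d$, let $\HH_e\subseteq\HG_d\PP^N$ be the closure of the set of disjoint unions of $d-2e-2$ reduced points and an irreducible scheme with Hilbert function $(1,e,e,1)$. Iarrobino and Emsalem discovered that $\HH_6$ is a component (see \cite{IE} and \cite[Lemma 6.21]{IK}). Szafarczyk \cite{Sz} proved the same for all $e\ge8$, while Bertone, Cioffi and Roggero \cite{BCR} showed that $\HH_7$ is smoothable.

It is harder to prove that a list of components is complete. The closest earlier work is that of Casnati, Jelisiejew and Notari \cite{CJN}. They proved that $\HG_d\PP^N$ is irreducible for $d\le13$, and that $\HH_6$ is the only further component for $d=14$. We extend this classification to the largest range of degrees in which cubics account for all nonsmoothable components.

\begin{mainthm}\label{A}
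For $d\le23$ and every $N$, the irreducible components of $\HG_d\PP^N$ are $\HGgen_d\PP^N$ and the loci $\HH_e$ with
\[e\in\{6,8,9,10\},\qquad e\le N,\qquad 2e+2\le d.\]
They are generically smooth, and $\HG_d\PP^N$ is connected.
\end{mainthm}

\begin{mainthm}\label{B}
The scheme $\HG_{24}\PP^8$ has a generically smooth component of dimension $190$ whose general point is an irreducible scheme with Hilbert function $(1,8,10,4,1)$. For all $d\ge24$ and $N\ge8$, the scheme $\HG_d\PP^N$ has a component different from $\HGgen_d\PP^N$ and from every $\HH_e$.
\end{mainthm}

The graded Gorenstein quotient of the algebra in Theorem~\ref{B} is a complete intersection. The existence of nonsmoothable algebras for which this quotient is smoothable is attributed to Wu in the 2026 version of \cite{Jel}. We do not list all components in degree $24$, and we make no claim of optimality for a fixed $N\le7$.

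The paper is organised as follows. Section~\ref{s:prel} collects the tools. In Section~\ref{s:closure} we take a Gorenstein algebra $k[x_1,\dots,x_n]/I$ which is not a limit of reducible ones, and prove that the integral closure $\fa$ of $I$ satisfies
\[I:\fa\subseteq\fa\qquad\text{and}\qquad \JJ(\fa^{n-1})\subseteq I\cap\fa^2 .\]
These inclusions hold in every length. Section~\ref{s:forms} treats cubics and quartics with few derivatives. In Section~\ref{s:small} we show that $\fa$ is the square of the maximal ideal when the length is at most $23$. Section~\ref{s:proof} excludes socle degree greater than three and proves both theorems.

\subsection*{Notation}
\begin{tabular}{p{3.2cm}p{11.8cm}}
$S$, $S_j$, $\m$ & the ring $k[x_1,\dots,x_n]$, its forms of degree $j$, the ideal of the origin.\\
$\ev_p$ & evaluation at a point $p$.\\
$\Ap(f)$ & the apolar algebra $S/\ann(f)$ of a functional $f$.\\
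$\rk_Jf$ & the rank of the form $(\sigma,\tau)\mapsto f(\sigma\tau)$ on an ideal $J$; $\rk f=\rk_Sf$.\\
$\JJ(J^c)$ & the multiplier ideal of $J$ with exponent $c$.
\end{tabular}

\section{Preliminaries}\label{s:prel}

\subsection{Functionals and apolar algebras}

For a linear map $f\colon S\to k$ and $\sigma\in S$, put $(\sigma f)(\tau)=f(\sigma\tau)$ and $\ann(f)=\{\sigma\mid\sigma f=0\}$. If $\rk f$ is finite, then $\Ap(f)$ is Gorenstein of length $\rk f$. Every finite Gorenstein quotient of $S$ arises in this way. We identify functionals on $S_j$ with forms of degree $j$ in the dual variables. Then $S$ acts by differentiation, and evaluations are powers of linear forms.

Let $I=\ann(f)$. The orthogonal complement of an ideal $J$ is $I:J$. We call an $\m$-primary ideal $J$ \emph{coisotropic} if $I:J\subseteq J$. Larger $\m$-primary ideals are then coisotropic as well.

\begin{lem}\label{rank}
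For $\m$-primary $J$ we have $\rk f\le 2\dim S/J+\rk_Jf$. If the ranks are finite, equality holds exactly when $J$ is coisotropic.
\end{lem}
\begin{proof}
Add the equalities $\dim(I:J)/I=\dim S/(I+J)$ and $\dim S/(I:J)=\dim S/(J+(I:J))+\rk_Jf$.
\end{proof}

We use the Cayley--Bacharach theorem \cite{EGH} in the following form. Let $m-1$ quadrics cut out distinct reduced points $[p_b]\in\PP^{m-1}$. Up to a scalar there is exactly one relation $\sum\omega_b\ev_{p_b}=0$ on forms of degree $m-2$, and all $\omega_b$ are nonzero. The relations on forms of degree $m-3$ have coefficients $\omega_bl(p_b)$ with $l$ linear. A form annihilated by the quadrics is a combination of the $\ev_{p_b}$.

\subsection{Cleavability}

A finite local algebra is \emph{cleavable} if it is a flat limit of nonlocal ones; in \cite{CJN} this is called limit-reducible. Being uncleavable is an open condition in flat families. It does not depend on the embedding, and neither does smoothness of the corresponding point of the Hilbert scheme.

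Let $f_s$ be a family of functionals over an integral base, whose generic rank is at most $\rk f_0=d$. Then the algebras $\Ap(f_s)$ form a flat family near $s=0$. Indeed, choose $d$ monomials with invertible Gram matrix; the orthogonal complement of their span is the radical. We usually take $k[[\eps]]$ as the base, and compute ranks over $k((\eps))$.

\begin{lem}\label{move}
Suppose that $f$ vanishes on a power of $\m$ and $J$ is coisotropic. Let $f_\eps\colon J^2\to k[[\eps]]$ be linear, with $f_0=f|_{J^2}$ and $\rk_Jf_\eps\le\rk_Jf$. If $f_\eps$ vanishes on no power of $\m$, then $\Ap(f)$ is cleavable.
\end{lem}
\begin{proof}
Extend $f_\eps$ to $S$ so that $f_0=f$. By Lemma~\ref{rank} the family is flat and $J$ is coisotropic for $f_\eps$. So the support of the generic fibre contains the origin. By assumption it contains another point.
\end{proof}

\begin{lem}\label{hensel}
Let $T\subseteq S$ be a finite-dimensional subspace, $p_b$ finitely many points and $a_b\in k^*$. Suppose that no nonzero element of $T$ vanishes together with its differential at every $p_b$. Then each linear map $T\to k[[\eps]]$ reducing to $\sum a_b\ev_{p_b}$ equals $\sum a_b(\eps)\ev_{p_b(\eps)}$ for some power series with $a_b(0)=a_b$ and $p_b(0)=p_b$.
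\end{lem}
\begin{proof}
The hypothesis says that $(a_b,p_b)\mapsto\sum a_b\ev_{p_b}\in T^*$ has surjective differential.
\end{proof}

\subsection{Reductions and multiplier ideals}

Let $J$ be $\m$-primary. Let $\gamma\colon S\to k[t]$ be a nonconstant arc through the origin, and let $a$ be the least order of an element of $\gamma(J)$. The coefficient of $t^a$ defines a functional $\lambda\colon J\to k$ vanishing on $\m J$. Its nonzero multiples will be called \emph{limit points} of $J$. Up to scalars, these are the points over the origin of the blow-up of $J$. Thus $K\subseteq J$ is a reduction of $J$ at the origin if and only if no limit point of $J$ vanishes on $K$. The form $\lambda\otimes\lambda$ is induced by a functional on $J^2$, namely $\lim_{\eps\to0}\eps^{-2a}\ev_{\gamma(\eps)}$.

For multiplier ideals we refer to \cite[Chapter 9]{Laz}. Recall that $\JJ(J^c)$ depends only on the integral closure of $J$, and that $J\cdot\JJ(J^c)\subseteq\JJ(J^{c+1})$. For a monomial ideal $J$, Howald's theorem \cite{How} says that a monomial $u$ lies outside $\JJ(J^c)$ if and only if there are weights $w_i\ge0$ with
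\begin{equation}\label{howald}
w(\sigma)\ge1\ \text{ for all monomials }\sigma\in J,\qquad w(u)+\textstyle\sum_i w_i\le c .
\end{equation}
If $\operatorname{in}$ denotes the limit under a one-parameter subgroup of $GL_n$, then
\begin{equation}\label{initial}
\JJ((\operatorname{in}J)^c)\subseteq\operatorname{in}\JJ(J^c).
\end{equation}
This is the restriction theorem applied to the special fibre of the degeneration.

\subsection{Linear syzygies}

A projective variety satisfies $N_{2,p}$ if its ideal is generated by quadrics and the resolution of its coordinate ring is linear up to the $p$-th step. We need three facts. The quadratic Veronese varieties satisfy $N_{2,5}$ \cite{JPW}. The Segre varieties $\PP^a\times\PP^b$ satisfy $N_{2,3}$ \cite{Las,PW}. For $p\ge2$, projection from a smooth point of the variety turns $N_{2,p}$ into $N_{2,p-1}$ \cite{HK}. The next lemma is a special case of results of \cite{EGHP}; our use of it follows \cite{BSV}.

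\begin{lem}\label{N2p}
Let $X$ satisfy $N_{2,p}$, and let $\Lambda$ be a linear space of dimension less than $p$ disjoint from $X$. Then every quadric on $\Lambda$ is the restriction of a quadric containing $X$.
\end{lem}
\begin{proof}
The resolution restricts to an exact complex $\cdots\to F_2\to F_1\to\OO_\Lambda\to0$. For $1\le i\le\dim\Lambda$ the sheaf $F_{i+1}(2)$ is a sum of copies of $\OO(-i)$, so its $H^i$ vanishes. Hence $H^0(F_1(2))\to H^0(\OO_\Lambda(2))$ is onto.
\end{proof}

\section{Integral closure of the apolar ideal}\label{s:closure}

In this section $A=S/I=\Ap(f)$ is uncleavable, supported at the origin and of length $d\ge3$. We denote the integral closure of $I$ by $\fa$. The first lemma splits off one point, in the spirit of the ray families of \cite{CJN}.

\begin{lem}\label{one}
Let $J$ be coisotropic and $v\in J$. If $\lambda=vf|_J$ is a limit point of $J$, then $\lambda(v)=0$.
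\end{lem}
\begin{proof}
Otherwise, subtracting $\lambda\otimes\lambda/\lambda(v)$ from $f$ lowers $\rk_J$ by one. The subtracted form is a limit of multiples of evaluations away from the origin, so Lemma~\ref{move} applies.
\end{proof}

\begin{prop}\label{coiso}
The ideal $\fa$ is coisotropic.
\end{prop}
\begin{proof}
Take a longest chain of coisotropic ideals $\m=J_1\supset\dots\supset J_l=J$ in which $J_{i+1}$ is the kernel of a limit point $\lambda_i$ of $J_i$. It suffices to prove $J\subseteq\fa$. If this fails, some limit point $\lambda$ of $J$ vanishes on $I$. Let $\gamma$ and $a$ be its arc and order, and write $\lambda=vf|_J$ with $v\in S$. Then $\m v\subseteq I:J\subseteq J$.

If $v\in J$, then $I:\ker\lambda=(I:J)+kv$ lies in $\ker\lambda$ by Lemma~\ref{one}, and the chain can be extended. So $v\notin J$. Also $v\in\m$, since otherwise $\m\subseteq I:J\subseteq J$, which gives $d=2$. Hence $J'=J+kv$ is a coisotropic ideal. Let $\mu\colon J'\to k$ vanish on $J$ and send $v$ to $1$. Then $\mu=wf|_{J'}$ for some $w\in I:J$, and $\lambda(w)=f(vw)=1$.

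\emph{Case 1: $\ord\gamma(v)<a$.} Here $\mu$ is a limit point of $J'$. Extend $\lambda$ by $\lambda(v)=0$ and put
\[\beta=\mu\otimes\lambda+\lambda\otimes\mu+f(v^2)\,\mu\otimes\mu .\]
On $J'$, the radical of $f-\beta$ contains $v$, $w$ and the radical of $f$. So $f-\beta$ has rank at most $\rk_{J'}f-2$. On $J'$ we also have
\[e_\eps:=\ev_{\gamma(\eps)}/v(\gamma(\eps))=\mu+c\eps^b(\lambda+O(\eps))\]
with $c\ne0$ and $b>0$. Thus $\beta$ is the limit of the forms
\[\beta_\eps=(e_\eps\otimes e_\eps-\mu\otimes\mu)/(c\eps^b)+f(v^2)\,\mu\otimes\mu,\]
which have rank at most two. Lemma~\ref{move}, applied to $f-\beta+\beta_\eps$, gives a contradiction.

\emph{Case 2: $\ord\gamma(v)\ge a$.} Now $\lambda$ extends to a limit point of $J'$. After adding a multiple of $w$ to $v$, this extension is $vf|_{J'}$. Lemma~\ref{one} gives $\lambda(v)=0$. Extend the functional inducing $\lambda\otimes\lambda$ from $J'^2$ to a functional $\psi$ on $S$, and put $f_s=f+s\psi$. As $v$ is isotropic, $f_s$ and $f$ have the same radical on $J'$. By Lemma~\ref{rank}, for general $s$ the algebra $S/I_s=\Ap(f_s)$ is uncleavable, $J'$ is coisotropic for $f_s$, and $I_s:J'=I:J'\subseteq J$. Moreover $\mu=(w-sv)f_s|_{J'}$.

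Choose $i$ with $v\in J_i\setminus J_{i+1}$ and put $c=\lambda_i(v)\ne0$. Then $J_i\supseteq J'$ is coisotropic for $f_s$. Since $\lambda_i$ vanishes on $J\supseteq I_s$, we can write $\lambda_i=uf_s|_{J_i}$. On $J'$ we have $\lambda_i=c\mu$, so $u-c(w-sv)\in I_s:J'\subseteq J$. Therefore $u\in J_i$ and $\lambda_i(u)=-sc^2\ne0$, contrary to Lemma~\ref{one}.
\end{proof}

\begin{remark}\label{perturb}
Let $g$ be a functional vanishing on $\fa^2$. By Lemma~\ref{rank}, for general $s$ the algebra $\Ap(f+sg)$ is uncleavable of length $d$, and $\fa$ is coisotropic for it. Being a reduction is an open condition, so $\fa$ is still the integral closure of its ideal.
\end{remark}

The deformation used next is a biliaison on a Gorenstein curve, in the sense of \cite{Har}.

\begin{prop}\label{mult}
We have $\JJ(\fa^{n-1})\subseteq I\cap\fa^2$ and $\JJ(\fa^{n-2})\subseteq\fa$.
\end{prop}
\begin{proof}
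Let $C$ be cut out by $n-1$ general linear combinations of generators of $I$. It is a reduced complete intersection curve, smooth away from the origin. Put $R=\OO_{C,0}$. Since
\[\operatorname{Hom}(IR,R)/R\simeq\operatorname{Ext}^1_R(A,R)\simeq A,\]
there is a rational function $z$ on $C$ with $IR=\{\sigma\in R\mid\sigma z\in R\}$. Shrink $C$ so that $z$ is regular away from the origin.

The map $1+\eps z\colon I\OO_C[\eps]\to\OO_C[\eps]$ is injective modulo $\eps$. So its cokernel, completed at the origin and $\eps=0$, is a finite flat deformation of $A$. The generic fibre has length $d+\sum_b\ord_b(1+\eps z)$ at the origin, where $b$ runs over the branches of $C$. If $z$ had a pole, this would be less than $d$. The remaining part of the fibre lies at smooth points of $C$, so $A$ would be cleavable. Hence $z$ is integral over $R$, and the conductor of $R$ lies in $IR$.

Take a log resolution $X\to\mathbb A^n$ with $I\OO_X=\OO_X(-D)$. The strict transform $\widetilde C$ is a smooth complete intersection of $n-1$ sections of $\OO_X(-D)$. By adjunction, the product of a generator of $\omega_C$ and an element of $\JJ(\fa^{n-1})=H^0(K_{X/\mathbb A^n}-(n-1)D)$ is regular on $\widetilde C$. Such an element therefore lies in the conductor, which proves $\JJ(\fa^{n-1})\subseteq I$.

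By Remark~\ref{perturb}, every functional vanishing on $\fa^2$ now vanishes on $\JJ(\fa^{n-1})$, so $\JJ(\fa^{n-1})\subseteq\fa^2$. Finally $\fa\cdot\JJ(\fa^{n-2})\subseteq I$, so $\JJ(\fa^{n-2})\subseteq I:\fa\subseteq\fa$.
\end{proof}

\section{Homogeneous forms with few derivatives}\label{s:forms}

For a form or a space of forms $U$, let $e(U)$ be the number of its essential variables, and let $\partial U=S_1U$. By a square we mean the square of a nonzero linear form. We use the following standard facts.
\begin{itemize}
\item[(F1)] A pencil of binary quadrics is spanned by two squares or has the form $L\cdot\spn{L,L'}$.
\item[(F2)] A space $D$ of ternary quadrics without squares has dimension at most $3$. If $\dim D=3$, then $D^\perp$ is a complete intersection, so the cubics $C$ with $\partial C\subseteq D$ form a line.
\item[(F3)] A bilinear map $k^a\times k^b\to k^c$ without zero divisors has $c\ge a+b-1$.
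\end{itemize}

\begin{lem}\label{cubics}
Let $U$ be a space of cubics such that $\partial U$ contains no square.
\begin{enumerate}
\item Every nonzero $C\in U$ has $e(C)\ge3$.
\item If $\dim U=2$, then $\dim\partial U\ge5$. If also $e(U)\ge5$, then $\dim\partial U\ge6$.
\item If $\dim U=3$, and $U$ and all its pencils have five essential variables, then $\dim\partial U\ge7$.
\end{enumerate}
\end{lem}
\begin{proof}
Part 1 follows from (F1). For the rest we work in the essential variables of $U$.

2. Suppose that no nonzero member of $U$ is annihilated by a nonzero linear form. Then $\dim\partial U\ge e(U)+1$ by (F3), and $e(U)\ge4$ by (F2), as needed. Otherwise let $U=\spn{C_1,C_2}$ with $L=\ann(C_1)_1\ne0$, and put $c=\dim\partial U/\partial C_1$. The space $LC_2$ has dimension $\dim L$. It is annihilated by $\{\xi\in S_1\mid\xi C_2\in\partial C_1\}$, so it involves at most $c$ variables. Hence $c\ge2$, and $c\ge3$ if $\dim L\ge2$. Both claims follow, since $\dim\partial U=e(C_1)+c$ and $e(U)=e(C_1)+\dim L$.

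3. Suppose $\dim\partial U\le6$. By (F3) some nonzero $C_1\in U$ has $L=\ann(C_1)_1\neq0$. Put $D=\partial U/\partial C_1$, so $\dim D\le3$. For $0\ne w\in L$, the space $wU$ is a pencil of quadrics. It involves at least three variables, and these lie in $wD$. Thus $\dim D=3$, $\dim L=2$, and every such $w$ is injective on $D$. The spaces $wD$ therefore form a subbundle $D\otimes\OO(-1)$ of the trivial bundle of linear forms on $\PP(L)$.

Take $C_2\in U\setminus kC_1$. As in Part 2, $LC_2$ is a pencil of quadrics in three variables, and it is not binary. So either its general member has rank three, or its members have a common factor. In both cases some fixed nonzero linear form is a derivative of $wC_2$ for general $w$. This gives a nonzero section of $D\otimes\OO(-1)$, which is absurd.
\end{proof}

The bound $\rho\ge6$ contained in the next proposition is known; compare \cite{Ble,BSV}.

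\begin{prop}\label{quartics}
Let $F\ne0$ be a quartic such that $S_2F$ contains no square. Put $e=e(F)$ and $\rho=\dim S_2F$. Then $e\ge4$. If $e=4$, then $\Ap(F)$ is a complete intersection of four quadrics and $\rho=6$. If $e\ge5$, then $\rho\ge8$. If $e=6$, then $\rho\ge10$.
\end{prop}
\begin{proof}
The algebra $B=\Ap(F)$ is a quotient of a complete intersection of $e$ quadrics, whose socle degree is $e$. This settles $e\le4$.

Suppose that $e\ge5$ and $\rho\le7$, or that $e=6$ and $\rho\le9$. By (F3) there are nonzero $a,b\in B_1$ with $ab=0$. The spaces $aB_1$ and $bB_1$ are orthogonal in $B_2$, so we may assume $e(aF)=\dim aB_1\le\rho/2$. Put $L=(0:a)_1$ and $U=LF$. As $LB_1$ is orthogonal to $aB_1$,
\[\dim U=e-e(aF),\qquad \dim\partial U\le\rho-e(aF).\]
If $\rho\le7$, then $e(aF)=3$, $\dim U\ge2$ and $\dim\partial U\le4$, contrary to Lemma~\ref{cubics}.

Let $e=6$ and $\rho\le9$. There are no pencils $P,P'\subseteq B_1$ with $PP'=0$, since $PB_1$ and $P'B_1$ would be orthogonal and of dimension at least five. So every pencil in $U$ has at least five essential variables, while $e(U)\le5$ because $aU=0$. Now $e(aF)=4$ contradicts Part 2 of Lemma~\ref{cubics}, and $e(aF)=3$ contradicts Part 3.
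\end{proof}

\section{Special forms of the integral closure}\label{s:small}

We keep the assumptions of Section~\ref{s:closure}. We also assume that $d\le23$ and that $n$ is the embedding dimension of $A$. Then $n\ge4$ by \cite{CN}, and $\fa\subseteq\m^2$. Put
\[K=I:\fa,\qquad h=\dim\m^2/\fa,\qquad r=\dim\fa/K,\qquad\rho=\rk_{\m^2}f .\]
The ideal $K$ contains $I$, so it is a reduction of $\fa$. By Lemma~\ref{rank},
\begin{equation}\label{budget}
2h+r=\rho=d-2n-2\le21-2n .
\end{equation}
Let $W\subseteq V\subseteq S_2$ be the spaces of quadratic parts of elements of $K$ and of $\fa$. The aim of this section is to prove $h=0$.

\subsection{A list of candidates}

\begin{lem}\label{five}
If $n\le5$, then $n=5$ and $\rho=0$.
\end{lem}
\begin{proof}
Let $\fb$ be a generic initial ideal of the ideal of lowest forms of $\fa$. It is strongly stable for $x_1>\dots>x_n$. By Proposition~\ref{mult} and \eqref{initial}, each monomial $u\notin\fb$ admits weights satisfying \eqref{howald} for $\fb$, with $c=n-2$. Exactly $h\le10-n$ monomials of degree at least two lie outside $\fb$. Let $x_n^j$ be the largest power of $x_n$ outside $\fb$.

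If $n=4$, the bound on $h$ forces $x_1^2,x_2^3,x_3^3\in\fb$. For $u=x_4^j$ we get $w(u)+\sum w_i\ge\frac12+\frac23+1>2$, a contradiction. So $n=5$.

If $x_4^2\notin\fb$, the bound on $h$ forces $x_1x_5,x_2x_4,x_3^2,x_4^3\in\fb$. For $u=x_4^2$ we get $w(u)+\sum w_i\ge1+1+\frac12+\frac23>3$. Hence $x_4^2\in\fb$, and always $w_1,\dots,w_4\ge\frac12$.

Suppose $j\ge2$. The weights for $u=x_5^j$ must be $(\frac12,\frac12,\frac12,\frac12,\frac1{j+1})$. So all five monomials $x_ix_5$ lie outside $\fb$, and $j=2$. But then $u=x_1x_5$ gives $w(u)+\sum w_i\ge\frac52+\frac23>3$. Thus $j=1$ and $\fa=\m^2$. Finally $\m^4=\JJ(\fa^4)\subseteq I$.
\end{proof}

Until the end of the section we suppose that $h>0$, so $n\ge6$. By \eqref{budget}, $h\le10-n\le4$. Let $\Delta\subseteq\PP^{n-1}$ be the base scheme of $V$.

\begin{prop}\label{list}
We have $\fa=V+\m^3$, where $V$ consists of all quadrics containing $\Delta$. One of the following holds.
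\begin{enumerate}
\item[(a)] $\Delta$ is a line and $r\le3$.
\item[(b)] $\Delta$ is the first order neighbourhood of a point in a linear subspace $\PP^2$ or $\PP^3$, and $r\le1$.
\item[(c)] $\Delta$ is curvilinear and linearly independent, of length $h\le3$, and $r\le5-h$.
\item[(d)] $\Delta$ is a reduced point, $n=7$, $r=5$ and $\m^6\subseteq I$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X$ be the blow-up of the origin, with exceptional divisor $E=\PP^{n-1}$.

\emph{Suppose that $\Delta$ is infinite.} It imposes at most four conditions on quadrics, so it contains a line, given by linear forms $x=(x_1,\dots,x_{n-2})$. Then $\fa\subseteq\fb=(x)\m+\m^3$. If $\fa=\fb$, we are in case (a).

Otherwise $n=6$ and $\dim\fb/\fa=1$. The blow-up $X'$ of $\fb$ is the blow-up of $X$ along the line. Let $E'$ be the strict transform of $E$, and $E''$ the new exceptional divisor. Then
\[K_{X'/\mathbb A^6}=5E'+9E'',\qquad\m\OO=\OO(-E'-E''),\qquad\fb\OO=\OO(-2E'-3E'').\]
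Since $\fa$ is integrally closed and of colength one in $\fb$, we have $\fa\OO=\m_q\fb\OO$ for a point $q\in X'$. In dimension six $\JJ(\m_q^5)$ is trivial, so $\JJ(\fa^5)=\JJ(\fb^5)\supseteq\m^3\fb$. Now $\m^3\fb\OO=\fb^2\OO(-E')$, so Proposition~\ref{mult} gives $\OO(-E')\subseteq\m_q^2$. This is impossible, as $E'$ is smooth.

\emph{Suppose that $\Delta$ is finite.} Then it has no collinear subscheme of length three. Its subschemes of length at most five therefore impose independent conditions on quadrics \cite[Lemma 34]{BGI}. As $h\le4$, so does $\Delta$.

Choose a linear form $t$ vanishing nowhere on $\Delta$. It is an equation of $E$ near $\Delta$. Write $\fa\OO_X=\fa_1\OO_X(-2E)$. The map $\m^2\to\OO_X/\fa_1$, $\sigma\mapsto\sigma/t^2$, is onto, as one sees by filtering by powers of $t$. Its kernel is $\fa$, because $\fa$ is integrally closed. So $\fa_1$ has colength $h$.

Let $\JJ_1=\JJ(\fa_1^{n-1})$. At a point $p\in\Delta$ there are three possibilities, in suitable formal coordinates. In each of them we find $\JJ_1$ from \eqref{howald}.
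\begin{enumerate}
\item[(i)] $\fa_1=(u_1,\dots,u_{n-1},a^j)$, and $\JJ_1=(1)$.
\item[(ii)] $(u_1,\dots,u_{n-2},ab)\subseteq\fa_1\subseteq(u_1,\dots,u_{n-2})+\m_p^2$, and $\JJ_1\supseteq\m_p$.
\item[(iii)] $\fa_1=(u_1,\dots,u_{n-3})+\m_p^2$, and $\JJ_1=\fa_1$.
\end{enumerate}
In (ii) the element $ab$ exists because $\fa_1$ has at least a pencil of initial quadrics modulo $(u)$.

The ideal $\JJ(\fa^{n-1})$ consists of the $\sigma\in\m^{n-1}$ with $\sigma/t^{n-1}\in\JJ_1$. It contains $\m^{n-3}\fa$ and maps onto $\JJ_1/\fa_1$, so it generates $t^{n-1}\JJ_1$ near $\Delta$. Proposition~\ref{mult} now gives
\begin{equation}\label{local}
t^{n-5}\JJ_1\subseteq\fa_1^2 .
\end{equation}
For $n=6$ this excludes (i) and (ii), and in (iii) it gives $t\in\fa_1$. For $n=7$ we have $h\le3$. In (i) we get $t^2\in(u,a^{2j})$. In (ii) we have $\fa_1=(u)+\m_p^2$ and $t^3\in(u)+\m_p^4$. Either way $t\in\fa_1$. For $n=8$ only (i) occurs, with $j\le2$, and $t^3\in(u,a^{2j})$ gives $t\in\fa_1$. For $n=9$ we have $\fa_1=\m_p$.

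So always $t\in\fa_1$, which gives the stated form of $\fa$. The bounds on $r$ follow from \eqref{budget}. In case (d) we have $\JJ(\fa^6)=\m^6$.
\end{proof}

\subsection{Cases (a), (b) and (c)}

In cases (b) and (c) the homogeneous ideal $I_\Delta$ is $2$-regular. Its square is then $4$-regular \cite{GGP}, so it is saturated in degrees at least four, and there it is generated by $V^2$. Since $\fa_1=I_\Delta+(t)$, comparison of homogeneous components gives
\begin{equation}\label{sat}
\m^j\fa^2=\{\sigma\in\m^{4+j}\mid\sigma/t^{4+j}\in\fa_1^2\}\qquad\text{for }j=0,1 .
\end{equation}

\begin{lem}\label{rzero}
In cases (a), (b) and (c) we have $r=0$.
\end{lem}
\begin{proof}
(a) Write $\fa=\m\fc$ with $\fc=(x)+\m^2$, and let $y=(y_1,y_2)$ be the remaining variables. The surjection $\m/\m^2\otimes\fc/\m\fc\to\fa/\m\fa$ turns functionals on $\fa/\m\fa$ into matrices. We claim that those of rank one are limit points.

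Write such a matrix as $(x_0,y_0)\otimes(x_0',z)$, where $z$ is a functional on $k[y]_2$. As $xy^2\subseteq\m\fa$, we have $x_0\otimes z=0$. Moreover $x_0\otimes x_0'$ and $y_0\otimes z$ are symmetric tensors. If $x_0\ne0$, the functional comes from the arc $(tx_0,ty_0)$. If $x_0=0$, then $z=cy_0^2$. For $c\ne0$ we use the arc $(t^2x_0'/c,ty_0)$, and $c=0$ is a limiting case. This proves the claim.

Thus the projective space of functionals on $\fa/(K+\m\fa)$, which has dimension at most two, misses the Segre variety. The $2\times2$ minors vanish in $\fa^2$. Lemma~\ref{N2p} gives $\fa^2=K\fa+\m\fa^2$. Hence $\fa^2=K\fa\subseteq I$, that is, $r=0$.

(b) Here $\fa=(x)\m+(z)^2+\m^3$, where $x$ and $z$ are groups of variables and there is one more variable $y$. Suppose $r=1$. Then $f$ induces a form $\lambda\otimes\lambda$ on $\fa$, with $\ker\lambda=K\supseteq\m\fa$. On quadrics in $x,z$ the functional $\lambda$ satisfies the Veronese equations, so it is evaluation at some $(x_0,z_0)$. Since $(y^2z_i)^2\in\m\fa^2$, we have $\lambda(y^2z_i)=0$.

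If $x_0\ne0$, the identities $y^3x_i^2=y(x_iy)^2$ and $(x_iy)x_j^2=(x_jy)(x_ix_j)$ show that $\lambda(y^3)=0$ and that $\lambda$ comes from an arc $t(x_0,z_0,y_0)$. If $x_0=0$, then $\lambda$ comes from an arc $(t^4x_0',t^3z_0,t^2y_0)$, or is a limit of such functionals. So $\lambda$ is a limit point vanishing on $K$, a contradiction.

(c) The variety $X_h=\operatorname{Proj}k[V]$ is obtained from the Veronese variety by $h$ projections from points, corresponding to a flag of subschemes of $\Delta$. We check that the centres are smooth points. The variety $X_1$ is the blow-up of a point of $\PP^{n-1}$, so only the third centre needs attention.

The variety $X_2$ is given by the quadrics $(x)_2+kq$, where $q=y_1y_2$ or $q=y_2^2$. A point outside the line $x=0$ has smooth image in $X_2$. In the remaining case we may assume that the third centre lies in the chart $x_1y_1\ne0$, because $\Delta$ is not collinear. This chart is the product of an affine space and the surface $ux_1=q(1,y_2)$. It is singular only if $q=y_2^2$, along $u=x_1=y_2=0$. A centre lying there would make $\Delta$ the first order neighbourhood of a point in a plane, which is not curvilinear.

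Hence $X_h$ satisfies $N_{2,5-h}$. Since $K$ is a reduction, $W$ has no zero on $X_h$. Also $\dim V/W\le r\le5-h$. Lemma~\ref{N2p} gives $WV=V^2$, so $\fa^2=K\fa+\m^3\fa$.

The ideal $\fa_1$ is locally generated by parameters, so it has no proper reduction. Thus $K/t^2$ generates it, and $K\m^3/t^5$ maps onto $\fa_1/\fa_1^2$. By \eqref{sat}, $\m^3\fa\subseteq K\m^3+\m\fa^2$. Nakayama's lemma gives $\fa^2=K\fa\subseteq I$.
\end{proof}

\begin{lem}\label{abc}
Cases (a), (b) and (c) do not occur.
\end{lem}
\begin{proof}
By Lemma~\ref{rzero}, $f$ vanishes on $\fa^2$ and $\rho=2h$. We apply Lemma~\ref{move} with $J=\m^2$.

In cases (b) and (c), \eqref{sat} gives a functional $g$ on $\OO_X/\fa_1^2$ with $f(\sigma)=g(\sigma/t^4)$ for $\sigma\in\m^4$. Its rank is at most $2h$, because $\fa_1$ is isotropic for it. In the affine chart of $X$, translate $g$ by $\eps$ in the coordinate $t$. This moves its support off $E$ and gives the required family.

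In case (a), the restriction of $f$ to $\m^4$ consists of binary forms $F_5$, $F_4$ and $G_j$, namely its values on $k[y]_5$, $k[y]_4$ and $x_jk[y]_3$. By Remark~\ref{perturb} we may take $F_5$ general. Fix six distinct points $[p_b]\in\PP^1$. We can scale the $p_b$ so that, for some $a_b\ne0$, the sum $\sum a_b\ev_{p_b}$ equals $F_5$ on quintics and vanishes on quartics. Write $F_4=\sum c_b\ev_{p_b}$ and $G_j=\sum a_b\xi_{bj}\ev_{p_b}$. Then
\[f_\eps=\eps^{-5}\sum_b(a_b+\eps c_b)\ev_{(x,y)=(\eps^2\xi_b,\ \eps p_b)}\]
tends to $f$ on $\m^4$ and has rank at most $6=\rho$.
\end{proof}

\subsection{Case (d)}

\begin{lem}\label{cased}
Case (d) does not occur.
\end{lem}
\begin{proof}
Take coordinates $y,x_1,\dots,x_6$ such that $\Delta$ is the point $p=(1,0,\dots,0)$. Write $Y^j$ for $\ev_p$ on $S_j$, and let $F$ and $F_5$ be the restrictions of $f$ to $S_4$ and $S_5$. As $K$ is a reduction, $W^\perp\subseteq S_2^*$ contains no square and no multiple of $Y$ outside $kY^2$. By (F1) it contains no pencil of binary quadrics.

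\emph{Step 1: if a cubic $C\notin kY^3$ has $\partial C\subseteq W^\perp$, then $\partial C$ has dimension at least three modulo $Y^2$.} No such cubic has fewer than three essential variables. So if the claim fails, then $C$ is ternary and $Y^2=aC$ for some $a\in S_1$. If $a(p)\ne0$, then some $C-cY^3$ is binary, which is impossible. If $a(p)=0$, then $C=XY^2+C'(Y,Z)$ in suitable variables. Now $\partial C/\partial Z$ and $Y^2$ span a binary pencil, again a contradiction.

\emph{Step 2: we may assume $F_5=Y^5$.} The form $F_5$ is annihilated by $W$. Since $\m^3$ is isotropic for $f$ and $\rho=7$, we have $\dim S_2F_5=\dim S_3F_5\le3$. If $F_5\notin kY^5$, Step 1 shows that $S_3F_5$ is a net of ternary quadrics without squares. Then (F2) gives $\dim S_2F_5=1$, a contradiction. So $F_5\in kY^5$, and we apply Remark~\ref{perturb}. It follows that $K=W+\m^3$, that $W$ is the radical of $F$ on $V$, and that $\dim V/W=5$.

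\emph{Step 3: reduction to four variables.} Let $L_0=\{\xi\in\spn x\mid\xi F\in kY^3\}$, and let $L$ be a complement of $L_0$ in $\spn x$. For $0\ne\xi\in L$, Step 1 shows that $\xi S_1$ has dimension at least three in $V/W$. Suppose $\dim L\ge4$. Since $VF\subseteq W^\perp$ and $\dim W^\perp=6$, (F3) gives nonzero $\xi,\xi'\in L$ with $\xi\xi'F=0$. Then $\xi S_1$ and $\xi'S_1$ are orthogonal in the five-dimensional space $V/W$, which is impossible.

So we may assume $x_4,x_5,x_6\in L_0$. A change of coordinates $x_i\mapsto x_i+c_iy^2$ preserves $\fa$, $W$ and $F_5$, and it adds $\sigma\mapsto\sum c_i\,(\partial\sigma/\partial x_i)(p)$ to $F$. We can therefore arrange that $x_4,x_5,x_6$ annihilate $F$, and work in $k[y,x_1,x_2,x_3]$.

\emph{Step 4: the deformation.} The system $W$ cuts out the reduced point $p$ in $\PP^3$. Choose general $q_1,q_2,q_3,\tau\in W$. The $q_i$ cut out eight distinct points $p_1=p,p_2,\dots,p_8$, and $\tau$ vanishes only at the first. We have $WF\subseteq kY^2$, and the differentials of the $q_i$ at $p$ are independent. After another change of coordinates as above, $q_iF=0$ for all $i$.

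Hence $F=\sum a_b\ev_{p_b}$. From $\tau F\in kY^2$ we get $a_b\tau(p_b)=\omega_b$ for $b\ne1$, where $\omega$ is a relation on quadrics. It is nonzero because $r>0$, so $\omega_1\ne0$. The quartic
\[F_\eps=\sum_b\frac{\omega_b}{(\tau+\eps y^2)(p_b)}\ev_{p_b}=F+\Big(\frac{\omega_1}{\eps}-a_1\Big)Y^4+O(\eps)\]
is annihilated by $q_1,q_2,q_3,\tau+\eps y^2$, so its rank on quadrics is at most six. Put $\delta=(a_1-\omega_1/\eps)^{-1}\in\eps k[[\eps]]$. Then $F_\eps+\delta^{-5}\ev_{\delta p}$ tends to $f$ on $\m^4$, and its rank on $\m^2$ is at most $7=\rho$. By Lemma~\ref{move}, $A$ is cleavable.
\end{proof}

All cases of Proposition~\ref{list} are now excluded, so $\fa=\m^2$.

\section{Proofs of the main theorems and the degree 24 case}\label{s:proof}

\subsection{Reduction to socle degree three}

\begin{thm}\label{alg}
An uncleavable local Gorenstein algebra of length $d$, where $2\le d\le23$, has Hilbert function $(1,n,n,1)$ with $n\in\{6,8,9,10\}$.
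\end{thm}
\begin{proof}
The algebra of length two is cleavable, so Section~\ref{s:small} applies and $\fa=\m^2$. If $\rho=0$, then $I:\m^2=\m^2$ and $d=2n+2$, so the Hilbert function is $(1,n,n,1)$. Such algebras are smoothable for $n\le5$ by \cite{CJN} and for $n=7$ by \cite{BCR}. It remains to exclude $\rho>0$. In that case $n\ge6$ by Lemma~\ref{five}.

Let $s\ge4$ be the socle degree and $F=f|_{S_s}$. The form $F$ is annihilated by $W$, which has no base point. Proposition~\ref{quartics}, applied to a quartic derivative of $F$, gives $\dim S_{s-2}F\ge6$. If $s\ge5$, then $\m^{s-2}$ is isotropic and $\rho\ge12$, contrary to \eqref{budget}. So $s=4$ and $\rho=\dim S_2F$. Proposition~\ref{quartics} and \eqref{budget} leave two cases. By Remark~\ref{perturb} we are free to perturb $f$ in degrees at most three.

\emph{Case 1: $e(F)=4$, $\rho=6$ and $n\in\{6,7\}$.} Let $x_1,\dots,x_{n-4}$ be the linear forms annihilating $F$. We may assume that the cubic $f|_{k[x]_3}$ involves all $n-4$ variables. Since $\binom{n-3}2<n$, there is a nonzero linear form $\ell$ with $f(\ell x_ix_j)=0$ for all $i,j$. It lies outside $\spn x$, so we can complete the coordinates by $y_1=\ell,y_2,y_3,y_4$. The ideal $J=(\ell)+\m^2$ is coisotropic, with
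\[\rk_Jf=8,\qquad J^2=k\ell^2\oplus\ell S_2\oplus\m^4 .\]

Take general generators $q_1,\dots,q_4$ of $\ann(F)\cap k[y]$. The equations $x=q_1=q_2=q_3=0$ define eight points $[p_b]$, at which $\ell$ and $q_4$ do not vanish. Scale them so that $\ell(p_b)=q_4(p_b)$, and write $F=\sum a_b\ev_{p_b}$. As $q_4F=0$, all $a_b$ are nonzero by Cayley--Bacharach. For the same reason $\sum a_b\ev_{p_b}$ vanishes on $\ell S_2$ and on $\ell^2$.

We apply Lemma~\ref{hensel} to $T=k\ell^2\oplus\ell\spn yS_1$. If $\ell(c\ell+Q)\in T$ is singular at all $p_b$, then so is $c\ell+Q$. Euler's formula gives $c=0$. Then $Q$ is singular along $x=0$, which forces $Q=0$. So there is $g_\eps=\sum a_b(\eps)\ev_{p_b(\eps)}$ which equals $\eps^2f$ on $\ell^2$ and $\eps f$ on $\ell\spn yS_1$. On $\ell x_ix_j$ its value is $O(\eps^2)$. Therefore $\eps^{-4}\sum a_b(\eps)\ev_{\eps p_b(\eps)}$ tends to $f$ on $J^2$, and $A$ is cleavable by Lemma~\ref{move}.

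\emph{Case 2: $e(F)=5$, $\rho\in\{8,9\}$ and $n=6$.} Let $x$ annihilate $F$. We may assume $f(x^3)\ne0$, and choose the other coordinates $y_1,\dots,y_5$ with $f(x^2y_i)=0$. We may also assume that the functional $G=xf$ on $k[y]_2$ is general. The space $W_0=\ann(F)\cap k[y]_2$ has dimension $15-\rho\ge6$ and no base point. So its general hyperplane $W_1=W_0\cap\ker G$ has no base point either.

Four general quadrics $q_i\in W_1$ cut out sixteen points $[p_b]\in\PP^4$, and $F=\sum a_b\ev_{p_b}$. The variety of quadruples in $W_1$ with a marked common zero is irreducible, and $F\neq0$. Hence all $a_b$ are nonzero. Rescale the $p_b$ so that $(a_b)$ is the Cayley--Bacharach relation on cubics. Write $G=\sum a_b\xi_b\ev_{p_b}$, and let $Q$ be the restriction of $\sum a_b\ev_{p_b}$ to $k[y]_2$.

For $w\in W_0$ the numbers $a_bw(p_b)$ give a relation on quadrics. So there is a linear form $l$ with $w(p_b)=l(p_b)$ for all $b$. The relation on cubics then gives $lQ=0$. The map $w\mapsto l$ has kernel $\spn{q_1,\dots,q_4}$, so the quadric $Q$ has rank at most $5-(11-\rho)=\rho-6$.

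We apply Lemma~\ref{hensel} to $T=k[y]_2\oplus k[y]_3$. If an element of $T$ is singular at all $p_b$, then both its homogeneous parts vanish there. So it equals $\sum(c_i+l_i)q_i$ with $c_i\in k$ and $l_i$ linear, and $c_i+l_i(p_b)=0$ for all $b$. If $c_i\ne0$, then $l_i\neq0$ and $l_iF=0$, contrary to $e(F)=5$. Hence the element is zero. We obtain a sum $\sum a_b(\eps)\ev_{p_b(\eps)}$ which equals $Q+\eps^2f$ on $k[y]_2$ and $\eps f$ on $k[y]_3$. Put
\[f_\eps=g_\eps+\eps^{-4}\sum_b a_b(\eps)\ev_{(x,y)=(\eps^2\xi_b,\ \eps p_b(\eps))} .\]
Here $g_\eps$ equals $-\eps^{-2}Q$ on $k[y]_2$ and $f$ on $x^3$. On $1,x,y_i,x^2,xy_i$ we choose its values so that $f_\eps$ agrees with $f$. On all other monomials it is zero. Then $f_\eps$ tends to $f$ on every monomial.

The module $Sg_\eps$ lies in the span of $g_\eps$, $xg_\eps$, $\partial Q$ and the functionals dual to the monomials $x$ and $1$. So $\rk f_\eps\le16+(\rho-6)+4=d$. The family is thus flat, and $A$ is cleavable.
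\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
A general point of an irreducible component is a disjoint union of uncleavable schemes. By Theorem~\ref{alg} each nonreduced one has length at least $14$, so there is at most one. The loci $\HH_e$ are irreducible \cite[Section 6]{CJN}. Hence every component is on the list.

Conversely, for $e=6$ and $e\ge8$, the apolar algebra of a general cubic in $e$ variables is uncleavable and gives a smooth point of the Hilbert scheme \cite{Sz}. Add $d-2e-2$ reduced points. The general member of the unique component through the resulting point has a connected component of length $2e+2$. So this component is $\HH_e$, and it is generically smooth. Reduced schemes are smooth points of $\HGgen_d\PP^N$.

Finally, let $f$ be the sum of the functionals dual to $x_1^3,\dots,x_e^3$. On $\m^2$ it is the limit of $\sum_i(\ev_{\eps p_i}-\ev_{-\eps p_i})/(2\eps^3)$, where the $p_i$ are the coordinate vectors. By Lemma~\ref{rank}, $\Ap(f)$ deforms to $2e$ points and a scheme of length two. So every $\HH_e$ meets the smoothable component.
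\end{proof}

\subsection{A new component in degree 24}

We perturb a connected sum of a quartic and a cubic. Deformations of connected sums of two cubics were studied by Oszer \cite{Osz}.

\begin{proof}[Proof of Theorem~\ref{B}]
Let $S=k[x_1,\dots,x_4,y_1,\dots,y_4]$. Consider the functionals vanishing on $\m^5$ whose quartic part has four essential variables and is apolar to a complete intersection of four quadrics. They form an irreducible family of dimension $16+25+165=206$. The three terms count the essential variables, the quartic and the part of lower degree. By Lemma~\ref{rank} their rank is at most $2\cdot9+6=24$. When equality holds, $\m^2$ is coisotropic and the Hilbert function is $(1,8,10,4,1)$. Each ideal then comes from a $24$-dimensional set of functionals. Moving the support, we obtain an irreducible locus $Z\subseteq\HG_{24}\PP^8$ of dimension $206-24+8=190$.

The tangent space at a Gorenstein point has dimension $\dim I/I^2$. It therefore suffices to find a point of $Z$ with $\dim S/I^2\le214$.

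\emph{The connected sum.} Let $F$ be the quartic with apolar ideal $I_F=(y_1^2,\dots,y_4^2)\subseteq k[y]$. The ideal of five general points of $\PP^3$ is generated by the vector $P=(P_1,\dots,P_5)^T$ of Pfaffians of a skew $5\times5$ matrix $\Theta$ of linear forms in $x$. The kernel of $\Theta$ is generated by $P$ \cite{BE}. For a general quadric $q_0$, the ideal $I_C=(P,q_0)\subseteq k[x]$ is the apolar ideal of a cubic $C$, with Hilbert function $(1,4,4,1)$. The functional $f_0=F+C$ has rank $24$, and its ideal is
\[I_0=(x_iy_j)+(I_F)+(I_C)+(\sigma_F-\sigma_C),\]
where $\sigma_F\in k[y]_4$ and $\sigma_C\in k[x]_3$ represent the two socles.

The ideal $I_0^2$ contains $(x)^2(y)^2$. Hence it contains $\sigma_FI_F$ and $\sigma_CI_C$, and so also $(y)^6$ and $(x)^5$. Put $\nu=\dim(k[x]/I_C^2)_4$. We count a spanning set of $S/I_0^2$.
\begin{itemize}
\item Polynomials in $y$ contribute at most $\dim k[y]/(I_F^2+(y)^6)=16+4\cdot15=76$.
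\item Polynomials in $x$ without constant term contribute at most $34+\nu$.
\item Mixed terms linear in $x$ contribute at most $4\dim(y)/(y)I_F=4\cdot19$. Those linear in $y$ contribute at most $4\dim(x)/(x)I_C=4\cdot15$. The $16$ terms $x_iy_j$ are counted twice.
\end{itemize}
Altogether $\dim S/I_0^2\le230+\nu$.

Let $\Gamma$ be the sum of the duals of $(k[y]/I_F^2)_5$ and $(k[x]/I_C^2)_4$, extended by zero to the other monomials. It is a subspace of $(I_0^2)^\perp$ of dimension $16+\nu$. For $\gamma\in\Gamma$ and a quadric $a\in I_0$, there is a unique linear form $\varphi(a)$ with $a\gamma=\varphi(a)f_0$. The map $\varphi$ vanishes on the $x_iy_j$, sends $(I_F)_2$ to $\spn y$, and sends $(I_C)_2$ to $\spn x$. It is zero only for $\gamma=0$.

\emph{The perturbation.} Choose a cubic $g$ such that the pairings given by $(l,q)\mapsto g(lq)$ have the following properties. The one on $\spn x\times(I_F)_2$ is perfect. The one on $\spn y\times(I_C)_2$ has rank four and right kernel $\spn{P_1,q_0}$. The ideals $I_\eps=\ann(f_0+\eps g)$ form a flat family in $Z$ near $\eps=0$. Let $\Lambda\subseteq(I_0^2)^\perp$ be the limit of the spaces $(I_\eps^2)^\perp$. If $\Lambda\cap\Gamma=0$, then for general $\eps$
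\[\dim S/I_\eps^2\le(230+\nu)-(16+\nu)=214,\]
as required.

So let $\gamma\in\Lambda\cap\Gamma$. Each $a\in I_0$ lifts to an element $a-\eps a'+\cdots$ of $I_\eps$, where $a'f_0=ag$. Suppose $\sum a_ib_i=0$ for some quadrics $a_i,b_i\in I_0$. Then $\sum(a_ib_i'+a_i'b_i)$ lies in the limit of $I_\eps^2$, so $\gamma$ vanishes on it. Since $\gamma(ab')=f_0(\varphi(a)b')=g(\varphi(a)b)$, we get
\begin{equation}\label{obs}
\textstyle\sum_i g\big(\varphi(a_i)b_i+\varphi(b_i)a_i\big)=0 .
\end{equation}

For $q\in(I_F)_2$ and $q'\in(I_C)_2$, the product $qq'$ is a quadratic expression in the $x_iy_j$. So \eqref{obs} gives
\begin{equation}\label{obs2}
g(\varphi(q)q')+g(\varphi(q')q)=0 .
\end{equation}
Taking $q'=q_0$, we find $\varphi(q_0)=0$.

Next apply \eqref{obs} to the relations $\sum_j(y_l\Theta_{ij})P_j=0$. The entries of $\Theta\varphi(P)$ lie in $(I_C)_2$, because $\Theta P=0$. By \eqref{obs} they lie in $\spn{P_1,q_0}$. Write $\Theta\varphi(P)=\alpha P_1+\beta q_0$ with $\alpha,\beta\in k^5$. Multiplying by $P^T$ gives
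\[(P^T\alpha)P_1+(P^T\beta)q_0=0 .\]
The quadric $q_0$ is irreducible and does not vanish at the five points, so $\alpha=\beta=0$. Thus $\varphi(P)$ is a vector of linear forms in the kernel of $\Theta$, hence zero. Now $\varphi$ vanishes on $(I_C)_2$, and by \eqref{obs2} it vanishes on $(I_F)_2$. So $\gamma=0$.

We have shown that the closure of $Z$ is a generically smooth component. Its general algebra is therefore uncleavable. For $d\ge24$ and $N\ge8$, embed it in $\PP^N$ and add $d-24$ reduced points. Every nearby scheme has a connected component of length $24$ and embedding dimension at most $8$. This is false for the general member of $\HGgen_d\PP^N$ and of each $\HH_e$, which proves the second assertion.
\end{proof}

\end{document}
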